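# Positive bisectional curvature does not imply the Euclidean dimension bound for harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a complete Kähler manifold with nonnegative bisectional curvature, the holomorphic functions of a given polynomial growth span a space of at most Euclidean dimension. We show that the corresponding bound for harmonic functions, which is the Kähler case of a question of Yau, is false. For every $c<15/8$ and every sufficiently large integer $D$ we construct a complete Kähler metric on $\mathbb C^2$ with positive bisectional curvature and Euclidean volume growth. Its space of harmonic functions of growth order at most $D$ has at least $c$ times the Euclidean dimension.

**Keywords and phrases:** Harmonic functions of polynomial growth, bisectional curvature, Kähler cones, boundary data, Lyapunov exponents

**Mathematics subject classification:** 53C55, 53C21, 58J05, 34D08

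## 1 Introduction

For a complete Riemannian manifold $M$ let $h_D(M)$ be the dimension of the space of harmonic functions with $|u|\le C(1+\operatorname{dist}(o,\cdot))^D$. Yau [Y] asked whether nonnegative Ricci curvature makes this number finite, and whether

$$h_D(M)\le h_D(\mathbb R^{\dim M}).\tag{1}$$

He raised the same question for holomorphic functions on Kähler manifolds with nonnegative bisectional curvature. There the sharp bound is true, by work of Ni [N] and Chen, Fu, Yin and Zhu [CFYZ]; see also Liu [L].

The aim of this article is to decide (1) for harmonic functions under this Kähler hypothesis. We show that it fails at all large integer orders, already in complex dimension two and with strictly positive bisectional curvature.

Finiteness of $h_D$ and the optimal power of $D$ are due to Colding and Minicozzi [CM1, CM2]. Li and Tam proved (1) for $D=1$ and for surfaces [LT1, LT2], which covers complex dimension one. Huang [H] found the asymptotics of $h_D$ under Euclidean volume growth and uniqueness of the tangent cone at infinity. Lin, Wang and Xu [LWX] obtained the Euclidean bound for three-manifolds with nonnegative sectional curvature and Euclidean volume growth.

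In the other direction, Donnelly [D] gave counterexamples with nonnegative Ricci curvature at non-integer orders. We also recall that Riemannian counterexamples at integer orders were announced in 2026 [O]. We quote that work from memory and use none of its results, but the strategy of moving the cross-sections slowly and averaging growth rates by permuting modes should be credited to it. Slowly moving cross-sections go back to Perelman [P] and Colding and Naber [CN]. Exchanging growth directions by small perturbations is an idea of Millionshchikov [M]; see also [BV]. To the best of our knowledge, the case of nonnegative bisectional curvature was open.

In the Kähler setting only one scalar potential can be perturbed, and the curvature condition is much stronger. Two observations overcome this. Moving the cross-section changes the radial bisectional curvature only to second order in the speed. Moreover, a change of potential couples two harmonic functions $u,v$ through the form $\partial\bar\partial u\wedge\partial\bar\partial v$, and the forms we need are generically independent.

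The article is structured as follows. Section 2 introduces a family of cones, metrics which move slowly through this family, and the boundary data of their harmonic functions. Section 3 contains the main theorem (Theorem 3.1) and the construction. Section 4 completes the proof by a comparison with the Euclidean count.

Throughout, the metric with potential $\varphi$ has Kähler form $\frac i2\partial\bar\partial\varphi$. We write $z_j=|z_j|e^{i\theta_j}$ and $\xi=\log|z|^2$. A function is *of class $\mu\in\mathbb Z$* if
$$u(e^{i\vartheta}z)=e^{i\mu\vartheta}u(z),\qquad u(\bar z)=\overline{u(z)}.$$
Each class is a real vector space. Real functions of class $0$ are called *symmetric*. The Laplacian of a metric with symmetric potential preserves every class. We fix a Hölder exponent $\alpha\in(0,1)$ and use the maximum principle and Schauder estimates [GT] freely.

## 2 The framework

### 2.1 Toric Kähler cones

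We use the standard moment map description of toric metrics [G].

**Definition.** A *profile* is a polynomial $\Theta$, positive on $(0,1)$, with $\Theta(0)=\Theta(1)=0$ and $\Theta'(0)=-\Theta'(1)=1$. The *round profile* is $\Theta_*=x(1-x)$.

Let $\kappa$ solve $\kappa''=\Theta(\kappa')$ with $\kappa'(0)=\frac12$ and $\kappa(0)=\log2$. Put
$$K_\Theta=\log|z_2|^2+\kappa(\log|z_1/z_2|^2),\qquad x=\kappa'(\log|z_1/z_2|^2).$$
Since $1/\Theta-1/\Theta_*$ is smooth on $[0,1]$, the function $h_\Theta=K_\Theta-\xi$ is smooth on $\mathbb{CP}^1$ and depends smoothly on $\Theta$. We have $h_{\Theta_*}=0$.

For $a>0$ the potential $r^2=e^{2t}=e^{aK_\Theta}$ defines the cone metric
$$g_\Theta=dr^2+r^2\Big(a^2\big(x\,d\theta_1+(1-x)d\theta_2\big)^2+\frac{a\,dx^2}{4\Theta}+a\Theta\,(d\theta_1-d\theta_2)^2\Big).$$
For $\Theta=\Theta_*$ and $a=1$ this is flat $\mathbb C^2$.

**Definition.** A *mode* is a pair $p=(m,j)\in\mathbb Z^2\times\mathbb N_0$. Its *charge* is $\mu=m_1+m_2$, and we only consider $\mu\ge2$. We put $l_p=|m_1|+|m_2|+2j$ and call $\nu_p=(l_p-\mu)/2$ the *level* of $p$.

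There are $l+1$ modes with charge $\mu$ and $l_p=l\in\mu+2\mathbb N_0$. With $w=m_1-\mu x$, consider the closure in $L^2(0,1)$ of the form
$$\mathfrak q(f)=\int_0^1\Big(\Theta f'^2+\frac{w^2}{4\Theta}f^2\Big)dx\qquad(f\in C_c^\infty(0,1)).$$
Its eigenvalues are simple. Let $E_p(\Theta)$ be the $j$-th one, counted from $0$, and let $f_p$ be a real normalized eigenfunction. The form domain does not depend on $\Theta$. Hence $E_p$ and $f_p$ can be taken real analytic on finite-dimensional convex sets of profiles [K, Chapter VII]. By the differential equation, $f_p$ is analytic also as an element of $C^2_{\rm loc}(0,1)$.

Let $e_p$ be $f_p(x)e^{im\cdot\theta}$, normalized in $L^2$ of the link $\{r=1\}$. Separation of variables gives the harmonic functions
$$u_p=r^{d_p}e_p,\qquad v_p=r^{-d_p-2}\,\overline{e_p},\qquad d_p+1=\sqrt{1+4E_p/a+\mu^2/a^2}.\tag{2}$$

If $\Theta$ is replaced by $b\Theta_*$ with $0<b\le1$, the eigenfunctions of $\mathfrak q$ are $x^{|m_1|/2b}(1-x)^{|m_2|/2b}$ times Jacobi polynomials. In particular,
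$$4E_p(\Theta_*)=l_p(l_p+2)-\mu^2,\qquad E_p(b\Theta_*)=\mu(j+\tfrac12)+bj(j+1)\ \text{ if }m_1,m_2\ge0.\tag{3}$$

**Lemma 2.1.** *Modes of level zero have $E_p=\mu/2$ and $d_p=\mu/a$. All other modes have $E_p>\mu/2$. If $a<1$ and $-\Theta''\ge2a$, then*
$$l_p\le d_p\le(l_p+1)/a.$$

*Proof.* Integration by parts gives
$$\mathfrak q(f)=\int\Theta\Big(f'-\frac{wf}{2\Theta}\Big)^2+\frac\mu2\int f^2 .$$
The nonzero solutions of $f'=wf/2\Theta$ behave like $x^{m_1/2}(1-x)^{m_2/2}$. They lie in the form domain exactly when $m_1,m_2\ge0$. This proves the first two claims.

The function $\Theta-a\Theta_*$ is concave, vanishes at both ends and has slopes $\pm(1-a)$ there. So
$$a\Theta_*\le\Theta\le(2-a)\Theta_*\le\Theta_*/a .$$
The min-max principle yields $aE_p(\Theta_*)\le E_p(\Theta)\le E_p(\Theta_*)/a$. Now apply (2) and (3). ∎

### 2.2 Slowly varying metrics

Fix $\frac58<a<a_0<1$. Let $s\mapsto\Theta(s)$ be a smooth $1$-periodic path of profiles of bounded degree. We assume that $-\partial_x^2\Theta(s)>2a_0$, and that $\Theta(s)=\Theta_*$ for $s$ near the integers. Define
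$$\beta(\xi)=a+(1-a)\big(1+\log(1+e^\xi)\big)^{-1/4},$$
$$F'(\xi)=\exp\Big(\xi+\int_{-\infty}^\xi(\beta-1)\Big),\qquad F(-\infty)=0.$$
Thus $F''=\beta F'$. For a large integer $S$ put
$$K=\xi\ \text{ on }\{\xi\le S^3\},\qquad K=\xi+h_{\Theta(\xi^{1/3})}\ \text{ on }\{\xi\ge S^3\},\qquad t=aK/2 .$$

**Proposition 2.2.** *Let $S$ be sufficiently large. Let $\chi$ be smooth, symmetric and supported in $\{\xi\ge S^3\}$. Assume that its derivatives of order at most four, taken in the product metric of $\mathbb R\times S^3$, are bounded by $\xi^{-2}$.*

*Then $F(K+\chi)$ is the potential of a complete Kähler metric on $\mathbb C^2$ with positive bisectional curvature and Euclidean volume growth. Moreover, $\operatorname{dist}(0,\cdot)=e^{(1+o(1))t}$.*

*Proof.* We show that the curvature is positive as a Hermitian form on $\operatorname{Sym}^2T^{1,0}$. Evaluating this form on the symmetric product of two vectors gives their bisectional curvature.

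Use coordinates $z=e^\zeta(\omega,1)$ or $z=e^\zeta(1,\omega)$ with $|\omega|\le1$. Let $V=\partial_\zeta$, and let $W\perp V$ satisfy $|W|^2=F'$. We work in the basis $VV,VW,WW$.

On $\{\xi\le S^3\}$ the metric is $U(2)$-invariant, as in [WZ]. A computation at $\omega=0$ shows that the form is diagonal, with entries
$$-F''(\log F'')'',\qquad-\beta'F',\qquad2(1-\beta)F'.$$
The last two are positive. With $\tau=e^\xi/(1+e^\xi)$ we have
$$\beta''=|\beta'|\Big(\frac{5\tau}{4(1-\log(1-\tau))}-(1-\tau)\Big)\le\frac58|\beta'| .$$
Hence $-(\log F'')''=|\beta'|-\beta''/\beta+\beta'^2/\beta^2>0$. At the origin the potential is smooth and equals $|z|^2-\frac{1-a}8|z|^4+O(|z|^6)$, so the curvature is positive there too.

Now let $\xi\ge S^3$, and write $K$ for $K+\chi$. All estimates below are uniform in $S$ and $\chi$. The metric matrix is
$$G=F'(K)H,\qquad H_{j\bar k}=\beta(K)K_jK_{\bar k}+K_{j\bar k},$$
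and $H$ is bounded and uniformly positive definite. Let a dot denote $\partial_\zeta$, which agrees with $\partial_{\bar\zeta}$ on these functions. Then
$$\dot K=1+O(\xi^{-2/3}),\qquad\dot H=O(\xi^{-2/3}),\qquad\ddot K,\ \ddot H=O(\xi^{-4/3}),$$
whereas $-\beta'\asymp\xi^{-5/4}$. Therefore
$$R(\cdot,\bar\cdot,V,\bar V)=-\ddot G+\dot GG^{-1}\dot G=F'\big(-(\beta'\dot K^2+\beta\ddot K)H-\ddot H+\dot HH^{-1}\dot H\big)=F'|\beta'|\,(H+o(1)).$$
So the block belonging to $VV,VW$ is bounded below by a positive multiple of $F'\xi^{-5/4}$.

For the remaining entries, freeze $\beta$ and $\Theta$ at the point under consideration. After division by $F'$, the derivatives of the potential of orders two to four differ by $O(\xi^{-2/3})$ from those of a multiple of the cone potential $e^{\beta K_\Theta}$. The curvature of this cone vanishes whenever one argument is $V$. On a unit vector orthogonal to $V$ it equals $-\Theta''-2\beta$.

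Thus the $WW$ diagonal entry is at least $(a_0-a)F'$ for large $\xi$, and the other entries in its row are $O(F'\xi^{-2/3})$. Since $\xi^{-4/3}=o(\xi^{-5/4})$, the form is positive definite once $S$ is large.

Finally, at infinity the metric is comparable to $F'(K)$ times the product metric, and $(\log F')'\to a$. This gives completeness and the claims on volume and distance. ∎

We fix such an $S$. Let $g_0$ be the metric with potential $F(K)$ and $\Delta_0$ its Laplacian. This metric is invariant under the full torus. For large integers $k$ put
$$\Theta_k=\Theta\big((2k/a)^{1/3}\big),\qquad\lambda_k=F(2k/a),\qquad\Omega_k=\{|t-k|\le1\}.$$
Norms and limits near $\Omega_k$ are always understood after the dilation $z\mapsto e^{k/a}z$. Along any subsequence with $\Theta_k\to\Theta$, the metrics $\lambda_k^{-1}g_0$ converge to $g_\Theta$ in $C^\infty_{\rm loc}(\mathbb C^2\setminus\{0\})$.

### 2.3 Boundary data of harmonic functions

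We begin with a standard graph transform.

**Lemma 2.3.** *Let*
$$P_k=\begin{pmatrix}A_k&B_k\\C_k&D_k\end{pmatrix}:\mathbb R\oplus H_{k+1}\to\mathbb R\oplus H_k$$
*be operators between Hilbert spaces. Assume that $A_k^{\pm1}$ is bounded, that $\limsup\|D_k\|/|A_k|<1$, and that $B_k,C_k\to0$.*

*Then for large $k$ there are linear maps $X_k:\mathbb R\to H_k$ and $Y_k:H_k\to\mathbb R$, tending to zero, such that $P_k$ maps the graphs of $X_{k+1}$ and $Y_{k+1}$ into those of $X_k$ and $Y_k$.*

*Proof.* The invariance conditions read
$$X_k=(C_k+D_kX_{k+1})(A_k+B_kX_{k+1})^{-1},\qquad Y_{k+1}=(A_k-Y_kC_k)^{-1}(Y_kD_k-B_k).$$
For $k\ge k_0$ both maps are uniform contractions of a small ball, and their values at $0$ tend to zero. Solve the first recursion backwards from infinity, and the second forwards from $Y_{k_0}=0$. ∎

**Proposition 2.4.** *Fix a charge $\mu$ and an integer $L$. Let $\mathcal I$ be the set of modes of charge $\mu$ with $l_i\le L$. There are $g_0$-harmonic functions $U_i$ $(i\in\mathcal I)$ of class $\mu$ on $\mathbb C^2$ and numbers $N_i(k)>0$ with the following properties, where $\hat u_{i,k}=U_i/N_i(k)$.*

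*(a) We have $\log\big(N_i(k+1)/N_i(k)\big)=d_i(\Theta_k)+o(1)$. Along subsequences with $\Theta_k\to\Theta$, we have $\hat u_{i,k}\to u_i$ in $C^\infty_{\rm loc}$.*

*(b) Let $k$ be large, and let $f\in C^\alpha$ be of class $\mu$ and supported in $\Omega_k$. There are a solution $G_kf$ of $\lambda_k\Delta_0G_kf=f$ and real numbers $\ell_{i,k}(f)$, all linear in $f$ and bounded by $C\|f\|$, such that*
$$G_k^+f:=G_kf-\sum_{i\in\mathcal I}\ell_{i,k}(f)\hat u_{i,k}\quad\text{satisfies}\quad|G_k^+f|\le C\|f\|e^{-L(k-t)}\ \text{ for }0\le t\le k+2 .$$

*(c) If $\Theta_k\to\Theta$ and $f_k\to f$ in $C^\alpha$, then*
$$\ell_{i,k}(f_k)\to-\frac1{2d_i+2}\int f\,v_i\,d\mathrm{vol}_{g_\Theta}.$$

*Proof.* Identify the spheres $\{t=k\}$ radially with $S^3$. As the space of boundary data on $\{t=k\}$ take the functions of class $\mu$ in $H^2(S^3)$. We use the norm $\|(1-\Delta)\,\cdot\,\|_{L^2}$ of the link of $g_{\Theta_k}$. Let $P_k$ map data on $\{t=k+1\}$ to the trace on $\{t=k\}$ of their harmonic extension to the ball.

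Suppose $\Theta_k\to\Theta$. For fixed smooth data the extensions subconverge, up to the boundary, to a bounded harmonic function on the truncated cone. Separation of variables identifies this limit. Thus $P_k$ converges on smooth data to the operator $e_i\mapsto e^{-d_i}e_i$. The $P_k$ are uniformly bounded from $C^0$ to $H^2$, and $H^2\subset C^0$ is compact. Hence the convergence holds in operator norm.

The operators $P_k$ preserve each torus weight $m$. Within one weight the $d_i$ are distinct, and $\Theta_{k+1}-\Theta_k\to0$. Applying Lemma 2.3 finitely many times, we split the boundary data into invariant lines and an invariant remainder:

- The lines are spanned by vectors $e_i(\Theta_k)+o(1)$, $i\in\mathcal I$. On them $P_k$ acts by the factors $e^{-d_i(\Theta_k)+o(1)}$.
- On the remainder $\|P_k\|\le e^{-L}$ for large $k$, since all other modes have $d_i\ge L+1$ by Lemma 2.1.

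Each invariant line defines an entire harmonic function $U_i$. This proves (a).

For (b) we construct a barrier. Let $\eta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
$$B(t)=\int_{t-k}^\infty\eta(s)e^{-s}ds .$$
Then $B''+B'\le0$. Since $\Delta_0t=(2+o(1))|\nabla t|^2$, we get $\Delta_0B\le\frac12B'|\nabla t|^2$. So $B$ is superharmonic, and $\lambda_k\Delta_0B$ is uniformly negative on $\Omega_k$. Exhaustion by balls gives a unique decaying solution $G_kf$, and $|G_kf|\le C\|f\|B$.

This solution is harmonic on $\{t<k-1\}$. Define $\ell_{i,k}(f)$ by requiring that the trace of $G_k^+f$ on $\{t=k-2\}$ lie in the invariant remainder. The bound on the remainder and the maximum principle give (b).

In (c), the functions $G_kf_k$ converge to the unique bounded decaying solution of $\Delta v=f$ on the cone. By variation of constants, the coefficient of $u_i$ in $v$ near the vertex is the stated integral. ∎

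## 3 A counterexample to the Euclidean bound

Our main theorem reads as follows.

**Theorem 3.1.** *Let $c<15/8$. For every sufficiently large integer $D$ there is a complete Kähler metric $g$ on $\mathbb C^2$ with positive bisectional curvature and Euclidean volume growth such that*
$$h_D(\mathbb C^2,g)\ge c\,h_D(\mathbb R^4).$$

We first fix the parameters. Choose
$$\tfrac58<\delta<a_1<a_0<b<1\qquad\text{with}\qquad\tfrac{15}8\delta^3>c .$$
Choose $\nu_0\ge1$ such that
$$\nu/b>\nu+\tfrac32\quad\text{and}\quad\nu^2/b>(\nu+1)(\nu+2)\qquad(\nu\ge\nu_0).\tag{4}$$
Let $D$ be large. For $2\le\mu\le\delta D$ define two sets of modes of charge $\mu$:
$$\mathcal B_\mu=\{p:\nu_p\ge\nu_0,\ l_p\le(3\delta D-\mu)/2\},\qquad\mathcal I_\mu=\{i:l_i\le3D\}.$$
We discard the charges for which $\mathcal B_\mu$ is empty. Our goal is to replace all growth rates in $\mathcal B_\mu$ by their mean.

Let $\mathcal U$ be the set of profiles of degree at most $N$ with $-\Theta''>2a_0$. It is an open convex subset of a finite-dimensional affine space, and it contains $\Theta_*$.

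**Lemma 3.2.** *For $N$ sufficiently large the following hold for every charge under consideration.*

*(a) If $p\ne q$ are modes of positive level in $\mathcal I_\mu$, then $E_p-E_q\not\equiv0$ on $\mathcal U$.*

*(b) Join $p,q\in\mathcal B_\mu$ by an edge if $E_p-E_q$ takes both signs on $\mathcal U$. The resulting graph is connected.*

*Proof.* Modes of different levels are separated at $\Theta_*$ by (3). For a mode of positive level, the derivative of $E_p$ at $\Theta_*$ in the direction $\dot\Theta$ is $\int\dot\Theta\,\Gamma_p$, where
$$\Gamma_p=g_+g_-/\Theta_*^2,\qquad g_\pm=\Theta_*f_p'\pm wf_p/2 .$$
The eigenvalue equation gives
$$g_\pm'\mp\frac{w}{2\Theta_*}g_\pm=-(E_p\pm\mu/2)f_p .$$
Here $f_p\asymp x^{|m_1|/2}$ near $0$, and $E_p>\mu/2$.

Compare leading terms. The function $g_\pm$ has exact order $|m_1|/2$ at $0$ if $\pm m_1>0$, and exact order $|m_1|/2+1$ otherwise. Hence $\Gamma_p$ is a polynomial with exact order $(|m_1|-1)_+$ at $0$. Likewise it has exact order $(|m_2|-1)_+$ at $1$.

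Let $p\ne q$ have the same level. Their weights $m,m'$ then differ in both components. If $\Gamma_p=\Gamma_q$, the orders force $m_1+m_1'\le1$ and $m_2+m_2'\le1$. This contradicts $\mu\ge2$. So $E_p-E_q$ vanishes at $\Theta_*$ and has nonzero derivative in the admissible direction $\Theta_*^2(\Gamma_p-\Gamma_q)$. This proves (a), and shows that any two modes of the same level are joined.

To connect a level $\nu\ge\nu_0$ with $\nu+1$, take $p=((\mu+\nu,-\nu),0)$ and $q=((1,\mu-1),\nu+1)$. At $\Theta_*$ we have $E_p<E_q$. Consider the profiles
$$\Theta^{(N)}=b\Theta_*+(1-b)\frac{1-x^N-(1-x)^N}{N}\in\mathcal U .$$
They converge uniformly to $b\Theta_*$ and lie between $b\Theta_*$ and $2\Theta_*$.

For $p$ we have $w\ge1$ and $w^2\ge4\nu(\nu+\mu)\Theta_*$. Hence
$$\liminf_{N\to\infty}E_p(\Theta^{(N)})\ge\nu(\nu+\mu)/b .$$
For $q$ use the eigenfunctions belonging to $b\Theta_*$ in the min-max principle. Dominated convergence and (3) give
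$$\limsup_{N\to\infty}E_q(\Theta^{(N)})\le\mu(\nu+\tfrac32)+(\nu+1)(\nu+2).$$
By (4), $E_p>E_q$ at $\Theta^{(N)}$ for large $N$. Only finitely many modes are involved, so one $N$ serves for all. ∎

Fix a spanning tree of each graph. Let $\mathcal P$ be the set of pairs $(i,p)$ of equal charge $\mu$ such that $p\in\mathcal B_\mu$, $i\in\mathcal I_\mu\setminus\{p\}$ and $\nu_i>0$. On the cone put
$$Q_{ip}=\partial\bar\partial u_p\wedge\partial\bar\partial v_i .$$

**Lemma 3.3.** *There are $a\in(a_1,a_0)$ and, for every tree edge $(p,q)$, profiles $\Theta^\pm_{pq}\in\mathcal U$ with the following properties.*

*(a) $\pm(d_p-d_q)>0$ at $\Theta_{pq}^\pm$.*

*(b) At each of these profiles the forms $\operatorname{Re}Q_{ip'}$, $(i,p')\in\mathcal P$, are linearly independent on $\{|t|<1\}$.*

*Proof.* By the symmetries of the cone,
$$Q_{ip}=e^{(d_p-d_i-2)t}\,e^{i(m_p-m_i)\cdot\theta}\,q_{ip}(x)\,dt\wedge dx\wedge d\theta_1\wedge d\theta_2$$
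with $q_{ip}$ real. So (b) holds if no $q_{ip}$ vanishes identically and the numbers $d_p-d_i$ are pairwise distinct.

In the coordinates $(t,x,\theta)$ the complex structure is rational in $a$, $x$ and $\Theta(x)$. Hence $q_{ip}(x)$ is analytic in $(\Theta,a)\in\mathcal U\times(0,\infty)$.

We first show that $Q_{ip}\neq0$ in flat space. There $u_p$ is a harmonic polynomial of bidegree $(\mu+\nu_p,\nu_p)$, and $v_i=\overline{u_i}\,|z|^{-2l_i-2}$. Up to a constant factor, the coefficient of $Q_{ip}$ is $\sum_{j,k}(u_p)_{j\bar k}(v_i)_{k\bar j}$. Multiplied by $|z|^{2l_i+6}$, it becomes a polynomial which is congruent modulo $|z|^2$ to
$$(l_i+1)(l_i+2)\,\nu_p(\mu+\nu_p)\,u_p\overline{u_i}.$$
The polynomial $|z|^2$ is irreducible in $\mathbb C[z,\bar z]$ and divides no nonzero harmonic polynomial. So $Q_{ip}\ne0$.

By this fact, Lemma 3.2(a) and analyticity, a dense set of $\Theta\in\mathcal U$ has two properties:

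- No $q_{ip}$ vanishes identically at $a=1$.
- In each $\mathcal I_\mu$, the $E_i$ of positive level are distinct.

Choose the profiles $\Theta^\pm_{pq}$ in this set with $\pm(E_p-E_q)>0$. Then (a) holds for every $a$.

Fix one of these profiles. The polynomials $1+4E_iX+\mu^2X^2$, for all charges and all $i\in\mathcal I_\mu$ of positive level, are distinct. They have simple roots because $E_i>\mu/2$. As they share the constant term $1$, their sets of roots are distinct. Their square roots therefore have distinct monodromy characters and are linearly independent.

By (2), no two of the functions $a\mapsto d_p-d_i$, $(i,p)\in\mathcal P$, coincide. Thus (b) fails only for a discrete set of $a$. ∎

We fix this $a$ and choose the periodic path $\Theta(s)$ in $\mathcal U$ as follows. For every tree edge $(p,q)$ there are $0<s_1<s_2<s_3<1$ such that the path equals $\Theta^+_{pq}$ near $s_1$ and $s_2$, equals $\Theta^-_{pq}$ near $s_3$, and satisfies
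$$\int_{s_1}^{s_2}(d_p-d_q)\,ds>0>\int_{s_2}^{s_3}(d_p-d_q)\,ds.\tag{5}$$
The intervals $[s_1,s_3]$ of different edges are disjoint. Such a path is obtained by resting long enough at each profile and then rescaling the period.

Apply Section 2 to this path, with $L=3D$. Let $k_1<k_2<\dots$ list the integers $\lfloor\frac a2(J+s_\iota)^3\rfloor$, for all edges, all $\iota\in\{1,2,3\}$ and all integers $J\ge J_0$. Here $J_0$ will be large. The sequence consists of consecutive triples, one for each edge in each period.

All matrices below act on $\bigoplus_\mu\mathbb R^{\mathcal B_\mu}$, with basis vectors $1_p$ and matrix units $I_{pq}$. Put
$$A_n=\operatorname{diag}\big(N_p(k_{n+1})/N_p(k_n)\big).$$
Suppose that diagonal matrices $\Lambda_n$ close to the identity are given, and let $M_n=A_n\Lambda_n$. For a triple $n,n+1,n+2$ belonging to the edge $(p,q)$, put $R=k_n^3$ and $\rho_{n'}=(M_{n'})_{pp}/(M_{n'})_{qq}$. Define
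$$X_n=\frac R{\rho_n}I_{pq},\qquad X_{n+1}=-\frac1RI_{qp},\qquad X_{n+2}=R\rho_{n+1}I_{pq}.\tag{6}$$

By (5) and Proposition 2.4(a), both $\log\rho_n$ and $-\log\rho_{n+1}$ are at least a positive multiple of $k_n^{2/3}$. Hence all $X_n$, and their derivatives with respect to the $\Lambda$'s, are $O(k_n^{-3})$. Although they are small, these matrices exchange $p$ and $q$ exactly:
$$M_{n+2}(1+X_{n+2})\,M_{n+1}(1+X_{n+1})\,M_n(1+X_n)=M_{n+2}M_{n+1}\,\Sigma\,M_n.\tag{7}$$
Here $\Sigma$ is the identity except for its $(p,q)$ block, which is
$$\begin{pmatrix}1&R\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1/R&1\end{pmatrix}\begin{pmatrix}1&R\\0&1\end{pmatrix}=\begin{pmatrix}0&R\\-1/R&0\end{pmatrix}.$$

Next we realize these matrices by a change of the potential.

**Proposition 3.4.** *For $J_0$ large there are a function $\chi$ as in Proposition 2.2 and diagonal matrices $\Lambda_n=1+O(k_n^{-3})$ with the following property. Let $g$ have potential $F(K+\chi)$. For each $\mu$ there is an injective linear map $y\mapsto u_y$ from $\mathbb R^{\mathcal B_\mu}$ into the $g$-harmonic functions of class $\mu$ such that*
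$$\sup_{\Omega_{k_n}}|u_y|\le C|y_n|,\qquad\text{where}\quad y_1=y,\quad y_{n+1}=M_n(1+X_n)y_n .$$

*Proof.* We write $G_n$, $\ell_{i,n}$, $\hat u_{i,n}$ for the objects of Proposition 2.4 at $k=k_n$. Constants do not depend on $n$ or $J_0$.

*Step 1: the controls.* Consider one of the cones of Lemma 3.3. Replace $K_\Theta$ by $K_\Theta+\varepsilon\psi$, where $\psi$ is smooth, symmetric and compactly supported in $\{|t|<1\}$. The potential changes to first order by $ar^2\psi$.

Since $\partial\bar\partial u_p$ is trace-free, the first variation of $\Delta u_p\,d\mathrm{vol}$ is a nonzero constant times $\partial\bar\partial(r^2\psi)\wedge\partial\bar\partial u_p$. By Stokes' theorem, its integral against $v_i$ is a nonzero real constant times
$$\int r^2\psi\,Q_{ip}=\int r^2\psi\operatorname{Re}Q_{ip}.$$
By Lemma 3.3(b), these numbers can be prescribed arbitrarily for $(i,p)\in\mathcal P$.

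For each of the finitely many cones choose a corresponding dual family $(\psi_\pi)_{\pi\in\mathcal P}$. On $\Omega_{k_n}$ we let $\chi$ be the dilate of $\sum_\pi c_{n,\pi}\psi_\pi$, with $c_n\in\mathbb R^{\mathcal P}$. Elsewhere $\chi=0$.

On $\Omega_{k_n}$ write $\lambda_{k_n}(\Delta_0-\Delta_g)=\mathcal E_n(c_n)$. The operators $\mathcal E_n(c):C^{2,\alpha}\to C^\alpha$ depend smoothly on $c$, uniformly in $n$, and $\mathcal E_n(0)=0$.

Let $\hat U_ny=\sum_py_p\hat u_{p,n}$. For a linear map $Z$ sending each $\mathbb R^{\mathcal B_\mu}$ into the functions of class $\mu$ in $C^{2,\alpha}(\Omega_{k_n})$, put
$$\Xi_n(c,Z)=\Big(-\ell_{i,n}\big(\mathcal E_n(c)(\hat U_n+Z)1_p\big)\Big)_{(i,p)\in\mathcal P}.$$
Then $\Xi_n(0,Z)=0$. By Proposition 2.4(a) and (c), we can normalize the dual families so that $\partial_c\Xi_n(0,0)\to1$.

The inverse function theorem now applies uniformly for large $J_0$. For small $Z$ and $\mathbf b$, the equation $\Xi_n(c,Z)=\mathbf b$ has a unique small solution. Solutions for two sets of data satisfy
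$$|c|\le2|\mathbf b|,\qquad|c-c'|\le C\big(|\mathbf b-\mathbf b'|+|\mathbf b|\,\|Z-Z'\|\big).\tag{8}$$

*Step 2: interaction between the shells.* The unknowns are linear maps $f_n$ which send each $\mathbb R^{\mathcal B_\mu}$ to $C^\alpha$ functions of class $\mu$ supported in $\Omega_{k_n}$. We assume $\|f\|:=\sup_n\|f_n\|\le\varepsilon$, with $\varepsilon$ small. In each charge define
$$T_n=1-\big(\ell_{i,n}(f_n1_p)\big)_{i,p\in\mathcal B_\mu}.$$
Let $\Pi(n',n)$ be the propagator of the recursion $y_{n+1}=A_nT_ny_n$.

By Lemma 2.1 and compactness of the path, there are $\gamma>\mu/a$ and $\sigma>0$ such that along the whole path
$$\gamma+3\sigma\le d_p\le L-3\sigma\qquad(p\in\mathcal B_\mu).$$
For small $\varepsilon$ and large $J_0$ it follows that
$$\|\Pi(n',n)\|\le\begin{cases}e^{(L-\sigma)(k_{n'}-k_n)},&n'\ge n,\\ e^{-(\gamma+\sigma)(k_n-k_{n'})},&n'<n.\end{cases}\tag{9}$$

Let $G_n^-$ be defined like $G_n^+$, but with only the modes of level zero subtracted. These have rate $\mu/a<\gamma$. Hence $|G_n^-\phi|\le C\|\phi\|e^{\gamma(t-k_n)}$ for $t\ge k_n$. On $\Omega_{k_n}$ put
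$$Z_n(f)=\sum_{n'<n}G^-_{n'}f_{n'}\Pi(n',n)+\sum_{n'\ge n}G^+_{n'}f_{n'}\Pi(n',n).$$
By (9), Proposition 2.4(b) and Schauder estimates, the term with index $n'$ has $C^{2,\alpha}$ norm at most $C\varepsilon e^{-\sigma|k_{n'}-k_n|}$. A difference of two propagators is estimated by telescoping, which costs only a factor $|n'-n|$. Therefore
$$\|Z_n(f)\|\le C\varepsilon,\qquad\|Z_n(f)-Z_n(f')\|\le C\|f-f'\|.\tag{10}$$

*Step 3: the fixed point.* Given $f$, let $\Lambda_n$ be the diagonal part of $T_n$, and define $X_n$ by (6). Let $\mathbf b_n\in\mathbb R^{\mathcal P}$ have the entries $(\Lambda_nX_n)_{ip}$ for $i\in\mathcal B_\mu$, and $0$ otherwise. Both $\mathbf b_n$ and its Lipschitz constant with respect to $f$ are $O(k_n^{-3})$.

Solve $\Xi_n(c_n,Z_n(f))=\mathbf b_n$ and set
$$\tilde f_n=\mathcal E_n(c_n)\big(\hat U_n+Z_n(f)\big).$$
By (8) and (10), we have $|c_n|+\|\tilde f_n\|\le Ck_n^{-3}$, and $f\mapsto\tilde f$ has Lipschitz constant $O(k_1^{-3})$. Fix $\varepsilon$ small and then take $J_0$ large. Banach's theorem gives a fixed point, and the resulting $\chi$ satisfies the hypothesis of Proposition 2.2.

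At the fixed point $T_n=\Lambda_n(1+X_n)$. Moreover, $\ell_{i,n}\circ f_n=0$ on $\mathbb R^{\mathcal B_\mu}$ for all $i\in\mathcal I_\mu\setminus\mathcal B_\mu$ of positive level.

*Step 4: the harmonic functions.* Put
$$u_y=\hat U_1y+\sum_{n\ge1}G_n^+f_ny_n .$$
The series converges locally in $C^{2,\alpha}$ by (9) and Proposition 2.4(b). Step 3 gives
$$G_n^+f_ny_n=G_n^-f_ny_n+\hat U_n(T_n-1)y_n,\qquad\hat U_nT_ny_n=\hat U_{n+1}y_{n+1}.$$
Telescoping, we find $u_y=(\hat U_n+Z_n(f))y_n$ on $\Omega_{k_n}$. On this shell we therefore have
$$\lambda_{k_n}\Delta_0u_y=f_ny_n=\mathcal E_n(c_n)u_y,$$
that is, $\Delta_gu_y=0$. Off the shells $g=g_0$ and $\Delta_0u_y=0$.

The same representation gives the asserted bound. It also gives injectivity, because $\hat U_1$ is bounded below and $Z_1(f)$ is small. ∎

**Proposition 3.5.** *The function $u_y$ has growth order at most $D$ whenever*
$$\bar d_\mu:=\frac1{|\mathcal B_\mu|}\sum_{p\in\mathcal B_\mu}\int_0^1d_p(\Theta(s))\,ds<D.$$

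*Proof.* It suffices to treat a basis vector $y$. By (7), $y_n$ is a multiple of a basis vector at the start of each triple. Let $p(s)$ be its label, where each transposition is applied at the middle parameter $J+s_2$ of its triple.

Up to time $k$ there are $O(k^{1/3})$ triples. The factors $R^{\pm1}$ and $\Lambda_n$ thus contribute $O(k^{1/3}\log k)$ to the logarithm of the amplitude. Within one triple this logarithm changes by $O(k^{2/3})$. Proposition 2.4(a) gives
$$\log|y_n|=\int_{k_1}^{k_n}d_{p(s)}(\Theta(s))\Big|_{s=(2t/a)^{1/3}}\,dt+o(k_n).$$

The product of the transpositions along all edges of a tree, in any order, is a single cycle, since each factor merges two cycles. Hence, for fixed $s$, the labels $p(s),p(s+1),\dots$ run cyclically through $\mathcal B_\mu$. The integrand is therefore periodic in $s$ with mean $\bar d_\mu$. It follows that $\log|y_n|=(\bar d_\mu+o(1))k_n$.

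Since $k_{n+1}/k_n\to1$, the maximum principle yields $|u_y|\le e^{(\bar d_\mu+o(1))t}$. The distance estimate in Proposition 2.2 finishes the proof. ∎

## 4 Comparison with Euclidean space

It remains to estimate the means $\bar d_\mu$ and to count the functions.

*Proof of Theorem 3.1.* The metric $g$ of Proposition 3.4 has the required geometry by Proposition 2.2.

In $\mathcal B_\mu$ the value $l_p$ runs in steps of two from $l_0=\mu+2\nu_0$ to some $l_1\le(3\delta D-\mu)/2$. The value $l$ occurs $l+1=(l_0+1)+(l-l_0)$ times. The constant weight has mean $(l_0+l_1)/2$. If $l_1>l_0$, the weight $l-l_0$ has mean $(l_0+2l_1+2)/3$. So the mean of $l_p$ is at most
$$\frac{l_0+2l_1+2}3\le\delta D+\frac{2\nu_0+2}3 .$$
By Lemma 2.1,
$$\bar d_\mu\le\frac{\delta D+\nu_0+2}{a_1}.$$
The numbers $\delta<a_1$ and $\nu_0$ do not depend on $D$. Hence $\bar d_\mu<D$ for all charges once $D$ is large, and Proposition 3.5 applies.

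Functions of class $\mu$ which are independent over $\mathbb R$ are independent over $\mathbb C$, because of the symmetry $u(\bar z)=\overline{u(z)}$. Their complex conjugates have class $-\mu$, and different classes are independent. Since $\Delta_g$ is a real operator, we obtain
$$h_D(\mathbb C^2,g)\ge2\sum_\mu|\mathcal B_\mu|=(1+o(1))\frac{(\delta D)^3}2\int_0^1\Big(\frac{(3-s)^2}4-s^2\Big)ds=\Big(\frac58+o(1)\Big)(\delta D)^3 .$$
On the other hand,
$$h_D(\mathbb R^4)=\sum_{l=0}^D(l+1)^2=\Big(\frac13+o(1)\Big)D^3 .$$
The quotient of these two expressions tends to $\frac{15}8\delta^3>c$. ∎

**Remark 4.1.** If $u$ is holomorphic, then $\partial\bar\partial u=0$, so no change of potential couples $u$ to another mode. This is why the modes of level zero were left out, and why the theorem is consistent with [N, CFYZ].

**Remark 4.2.** The metric depends on $D$. We do not claim that $15/8$ is optimal, and we do not treat complex dimensions above two.

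## References

[BV] J. Bochi and M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, *Ann. of Math.* 161 (2005).

[CFYZ] B.-L. Chen, X.-Y. Fu, L. Yin and X.-P. Zhu, Sharp dimension estimates of holomorphic functions and rigidity, *Trans. Amer. Math. Soc.* 358 (2006).

[CM1] T. H. Colding and W. P. Minicozzi II, Harmonic functions on manifolds, *Ann. of Math.* 146 (1997).

[CM2] T. H. Colding and W. P. Minicozzi II, Weyl type bounds for harmonic functions, *Invent. Math.* 131 (1998).

[CN] T. H. Colding and A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, *Geom. Funct. Anal.* 23 (2013).

[D] H. Donnelly, Harmonic functions on manifolds of nonnegative Ricci curvature, *Int. Math. Res. Not.* (2001).

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

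[G] V. Guillemin, Kaehler structures on toric varieties, *J. Differential Geom.* 40 (1994).

[H] X.-T. Huang, On the asymptotic behavior of the dimension of spaces of harmonic functions with polynomial growth, *J. Reine Angew. Math.* 762 (2020).

[K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.

[LT1] P. Li and L.-F. Tam, Linear growth harmonic functions on a complete manifold, *J. Differential Geom.* 29 (1989).

[LT2] P. Li and L.-F. Tam, Complete surfaces with finite total curvature, *J. Differential Geom.* 33 (1991).

[LWX] S. Lin, H. Wang and G. Xu, Eigenvalues on spheres, arXiv:2607.11544.

[L] G. Liu, Three-circle theorem and dimension estimate for holomorphic functions on Kähler manifolds, *Duke Math. J.* 165 (2016).

[M] V. M. Millionshchikov, A proof of the attainability of the central exponents of linear systems, *Siberian Math. J.* 10 (1969).

[N] L. Ni, A monotonicity formula on complete Kähler manifolds with nonnegative bisectional curvature, *J. Amer. Math. Soc.* 17 (2004).

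[O] OpenAI, preprints on counterexamples to the harmonic dimension comparison at integer degree, 2026 (quoted from memory).

[P] G. Perelman, A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone, in *Comparison Geometry*, MSRI Publ. 30, 1997.

[WZ] H.-H. Wu and F. Zheng, Examples of positively curved complete Kähler manifolds, in *Geometry and Analysis I*, Adv. Lect. Math. 17, 2011.

[Y] S.-T. Yau, Open problems in geometry, *Proc. Sympos. Pure Math.* 54, Part 1 (1993).
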